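\documentclass[12pt, reqno]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\def\Alt{\mathrm{Alt}}
\def\Rad{\mathrm{Rad}}
\def\Jas{J_{\mathrm{as}}}
\def\Joc{J_{\mathbb O}}
\def\fa{\mathfrak a}
\def\fb{\mathfrak b}
\def\fc{\mathfrak c}
\def\fg{\mathfrak g}
\def\fm{\mathfrak m}
\def\fp{\mathfrak p}
\def\fr{\mathfrak r}
\def\fs{\mathfrak s}
\def\fz{\mathfrak z}
\def\cB{\mathcal B}
\def\cL{\mathcal L}
\def\cM{\mathcal M}
\def\cO{\mathcal O}
\def\cR{\mathcal R}
\def\cW{\mathcal W}

\begin{document}

\title[The Specht problem for alternative algebras]
{The Specht problem for alternative algebras in characteristic zero}
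\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every variety of alternative algebras over a field of
characteristic zero is defined by finitely many identities. This was known
for associative algebras, for solvable algebras, and for varieties generated
by a finitely generated PI-algebra. The proof passes to a finite-dimensional
Lie superalgebra by means of the Tits construction and split null extensions,
and then replaces identities with their partial linearizations, in which some
variables are dotted. We also show that the multiplication algebra of an
alternative PI-algebra is a PI-algebra.
\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

Alternative algebras are the closest non-associative relatives of associative
algebras. An algebra is alternative if its associator
\[
 (x,y,z)=(xy)z-x(yz)
\]
is skew-symmetric in $x,y,z$. It is called a PI-algebra if it satisfies an
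identity that fails in some associative algebra.

The Specht problem for a class of algebras asks whether every variety in this
class can be defined by finitely many identities (see \cite{Dr} for a recent
survey). For associative algebras over a field of characteristic zero, the
answer is positive by the theorem of A.~R.~Kemer \cite{Kem}.
V.~V.~Shchigolev \cite{Shch} extended this theorem from T-ideals to T-spaces.

For alternative algebras, the answer is negative in characteristic 2
\cite{Med} and in characteristic 3 \cite{Pch}. In characteristic zero, the
finite basis property was proved by U.~U.~Umirbaev \cite{Um} for solvable
algebras and by A.~V.~Iltyakov \cite{Il1} for finitely generated PI-algebras.
The last theorem has analogues for Jordan algebras \cite{VZ} and for
representations of Lie algebras \cite{Il2}. However, a variety of PI-algebras
need not be generated by a finitely generated algebra, as the Grassmann
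algebra shows. To our knowledge, the general problem has remained open.

The purpose of this paper is to solve it: \emph{every variety of alternative
algebras over a field of characteristic zero has a finite basis of
identities} (Theorem~\ref{thm:Main}).

The method has points in common with the work of V.~Yu.~Gubarev and P.~S.~Kolesnikov on
Jordan dialgebras \cite{GK}. An identity of a dialgebra is obtained from an
ordinary identity by dotting one of its variables. In \cite{GK}, a dialgebra
is embedded into a current algebra over a split null extension by the rule
$a\mapsto \bar a+Ta$, and this embedding is combined with the
Tits---Kantor---Koecher construction. We also use a construction of this
type. The Tits construction, followed by embeddings of the above form, reduces
the problem to a finite-dimensional Lie superalgebra. The substitution
$x\mapsto x+Ty$ then turns a T-space into a space of dotted polynomials. The
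gain is that a dotted variable occurs just once, so substitutions in it make
this space a module over an associative PI-algebra.

In Section~\ref{sec2}, we collect the known results that will be used. The
main one is the nilpotency of the radical of the free alternative algebra
\cite{ZS}. We also reduce the problem to PI-algebras.

Multiplication algebras are studied in Section~\ref{sec3}. We show that the
multiplication algebra of an alternative PI-algebra satisfies an identity. For
finitely generated algebras this is due to I.~P.~Shestakov \cite{Sh}. As in
Kemer's theory, it allows us to pass to a finitely generated superalgebra.

In Section~\ref{sec4}, we construct the finite-dimensional Lie superalgebra.
Dotted variables and trace rings are introduced in Section~\ref{sec5}.

In Section~\ref{sec6}, the ascending chain condition is proved by induction on
the Krull dimension and on the degree of generators. The second induction is
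modelled on the one for FI-modules \cite{CEFN}. The determinant argument in
Proposition~\ref{prop:Control} goes back to Yu.~P.~Razmyslov and
K.~A.~Zubrilin (see \cite{Zub}).

\section{Preliminaries}\label{sec2}

\subsection{Identities and superalgebras}\label{subsec2.1}

The ground field $\Bbbk$ has characteristic zero. An algebra $B$ need not have
a unit, and $B^\#$ stands for its unital hull. A T-space of a relatively free
algebra is a subspace stable under all endomorphisms. Extension of scalars
preserves strict inclusions of T-spaces, so we assume $\Bbbk$ to be
algebraically closed.

A relatively free algebra on a space $V$ of countable dimension has the form
\[
 B=\bigoplus_{n\ge 1} B(n)\otimes_{S_n}V^{\otimes n},
\]
where $B(n)$ is its multilinear part of degree $n$. The numbers $\dim B(n)$
are its codimensions. Replacing $V$ with the superspace $\Bbbk^{e|e}$, we get
the relatively free superalgebra $B^{(e)}$ with $e$ even and $e$ odd
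generators. A T-space $I\subseteq B$ gives a subspace
$I^{(e)}\subseteq B^{(e)}$ stable under all even endomorphisms. If the Young
diagrams of all $B(n)$ lie in the hook with $e$ rows and $e$ columns, then
$I\mapsto I^{(e)}$ preserves strict inclusions \cite{BR}. Ideals of
superalgebras are assumed to be graded, and $\pi$ denotes the parity operator.

\subsection{Associative PI-algebras}\label{subsec2.2}

We need the following classical facts (see \cite{AGPR}).

\begin{enumerate}
\item[(A1)] The codimensions of an associative PI-algebra are exponentially
bounded, and its Young diagrams lie in a hook. A tensor product of two
PI-algebras is a PI-algebra (Regev, Amitsur---Regev).

\item[(A2)] A finitely generated associative PI-algebra has a homomorphism to
a matrix algebra over an extension field whose kernel is the largest nilpotent
ideal (Razmyslov---Kemer---Braun, Posner).

\item[(A3)] Let $E$ be a finitely generated $\Bbbk$-algebra of $n\times n$
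matrices over a commutative algebra, and let $C$ be generated by the traces of
elements of $E$. Then $C$ is finitely generated and $CE$ is a finite
$C$-module. For every homomorphism $\xi$ from $C$ to an algebraically closed
field, there is a semisimple $n$-dimensional representation $M_\xi$ of $E$
over this field with the character $\xi\circ\tr$ (Artin, Procesi).

\item[(A4)] Let $P$ be the free unital associative algebra on a space $W$, let
$J$ be its ideal, and $\bar P=P/J$. The homomorphism from $P$ to the split
null extension $\bar P\oplus T(\bar P\otimes W\otimes\bar P)$ given by
$w\mapsto \bar w+T(1\otimes w\otimes 1)$ has kernel $J^2$ (Lewin \cite{Lew}).
\end{enumerate}

\subsection{The free alternative algebra}

Let $\Alt$ be the free alternative algebra on $V$. Denote by $\Jas$ its
associator ideal and by $\Joc$ the ideal of identities of the octonion
algebra. The radical of $\Alt$ is $\Rad=\Jas\cap\Joc$
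\cite[Chapter~13]{ZSSS}. Recall that a product of two ideals of an alternative
(super)algebra is an ideal.

\begin{thm}[\cite{ZS}]\label{thm:ZS}
The ideal $\Rad$ is nilpotent. A prime alternative superalgebra of
characteristic zero is either associative or has zero odd part.
\end{thm}

It follows that a finite-dimensional prime alternative superalgebra is simple
and unital. Hence a finite-dimensional alternative superalgebra without
nonzero ideals of square zero is unital.

\begin{lem}\label{lem:Split}
There is a nonzero T-ideal $J\subseteq\Alt$ such that $J\cap\Jas=0$.
\end{lem}

\begin{proof}
Let $\mathfrak u$ be the largest ideal contained in the nucleus of $\Alt$. It
is a T-ideal, and $\mathfrak u\Jas=\Jas\mathfrak u=0$. Every nuclear element
$n$ satisfies $n(x,y,z)=(nx,y,z)=(x,y,z)n$, and $[x,y]^4$ is nuclear
\cite[Chapters 7, 8]{ZSSS}. So the commutator of two nuclear elements
annihilates all associators, and therefore lies in $\mathfrak u$. In
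particular, $[[x,y]^4,[z,t]^4]\in\mathfrak u$. Thus the image $I$ of
$\mathfrak u$ in the free associative algebra $P=(\Alt/\Jas)^\#$ is nonzero.

Multiplication induces a surjection $I\otimes_P I\to\mathfrak u^2$. Its
composition with $\mathfrak u^2\to P$ is injective, since $I$ is a free right
$P$-module. So we may take $J=\mathfrak u^2$.
\end{proof}

\section{Multiplication algebras}\label{sec3}

\subsection{Long words}

For an alternative algebra $B$, let $U(B)$ be the unital associative algebra
generated by symbols $L_a$, $R_a$, linear in $a\in B$, with the relations
\begin{equation}\label{eq:Env}
 L_{ab}-L_aL_b=[L_a,R_b]=R_bR_a-R_{ab},\qquad [L_a,R_a]=0 .
\end{equation}
Its modules are the bimodules $M$ for which the split null extension
$B\oplus M$ is alternative. By \eqref{eq:Env}, it is generated by $L_x,R_x$,
where $x$ runs over generators of $B$. In every alternative algebra,
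\[
 D_{a,b}=[L_a,L_b]+[L_a,R_b]+[R_a,R_b]:\ z\mapsto [[a,b],z]-3(a,b,z)
\]
is a derivation, and
\begin{equation}\label{eq:Dcyc}
 D_{ab,c}+D_{bc,a}+D_{ca,b}=0
\end{equation}
\cite[Chapter III]{Sch}. Hence \eqref{eq:Dcyc} holds in $U(B)$.

Let $U_n$ be the span of products of at most $n$ symbols. Denote by $l_a,r_a$
the images of $L_a,R_a$ in $\gr_1U(B)$. Relations \eqref{eq:Env} give
\[
 l_al_b=r_ar_b=-r_br_a,\qquad r_bl_a=l_ar_b+r_ar_b .
\]
Therefore, $\gr_nU(B)$ is spanned by the values of the two maps
\begin{equation}\label{eq:Two}
 \varphi(a_1,\dots,a_n)=r_{a_1}r_{a_2}\cdots r_{a_n},\qquad
 \psi(a_1,\dots,a_n)=l_{a_1}r_{a_2}\cdots r_{a_n}.
\end{equation}
For $n\ge3$ both are skew-symmetric, because $l_ar_br_c=l_al_bl_c$. In
particular, $U(B)$ is finite-dimensional if so is $B$. The image of $D_{a,b}$
in $\gr_2U(B)$ is $3r_ar_b$. So for $n\ge 3$ both maps satisfy
\begin{equation}\label{eq:Cyc}
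 \varphi(ab,c,\dots)+\varphi(bc,a,\dots)+\varphi(ca,b,\dots)=0 .
\end{equation}

Let $\Omega=S(V)\otimes\Lambda(V)$ be the algebra of polynomial differential
forms. We identify the elements of $S(V)$ with symmetrized products, so that
$v^m$ corresponds to $v^m$ for $v\in V$.

\begin{lem}\label{lem:Forms}
Suppose $\varphi$ is a skew-symmetric $n$-linear map on $\Alt$ satisfying
\eqref{eq:Cyc}, and $n\ge4$. For every $k\ge0$, the formula
\begin{multline*}
 \varphi^k(f\,dv_1\cdots dv_{2k}\,dw_2\cdots dw_n)\\
 =\varphi(f[v_1,v_2]\cdots[v_{2k-1},v_{2k}],w_2,\dots,w_n),
 \quad f\in S(V),\ v_i,w_j\in V,
\end{multline*}
defines a linear map on $\Omega^{2k+n-1}$ that vanishes on exact forms. (For
$k=0$, $f=1$ the right-hand side means zero.) The images of the maps
$\varphi^k$ span all values of $\varphi$.
\end{lem}

\begin{proof}
We omit the arguments that stay fixed. It follows from \eqref{eq:Cyc} that
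\[
 \varphi([a,b],c)+\varphi([b,c],a)+\varphi([c,a],b)=0 .
\]
Fix $a_0,\dots,a_n$. For a permutation $\sigma$, the element
$\mathrm{sgn}(\sigma)\varphi([a_{\sigma0},a_{\sigma1}],a_{\sigma2},\dots,a_{\sigma n})$
depends only on the pair $\{\sigma0,\sigma1\}$. This labels the edges of a
complete graph with at least five vertices, and the sum over every triangle is
zero. Then disjoint edges have equal labels, so all labels are equal, and so
they are zero. Thus $\varphi$ vanishes if one argument is a sum of commutators.
This includes associators, since
\[
 6(a,b,c)=[[a,b],c]+[[b,c],a]+[[c,a],b].
\]
For a commutator $\gamma$, relation \eqref{eq:Cyc} now gives
\begin{equation}\label{eq:Const}
 \varphi(\gamma a,b)=-\varphi(\gamma b,a).
\end{equation}
Hence $\varphi$ also vanishes on products of two commutators.

Put $\chi(a)=\varphi(a,\cdot,\dots,\cdot)$. Since $\chi$ kills commutators and
associators, the set $\{p\mid\chi(p\,\Alt^\#)=0\}$ is an ideal. It contains
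$[[a,b],c]$, because $\chi([[a,b],c]z)=\chi([a,b][c,z])=0$. So we may work
modulo the identity $[[a,b],c]=0$. The quotient is associative, its
commutators are central, and $[a,b][a,c]=0$ holds in it. It is spanned by the
elements $f\omega$, where $\omega=[v_1,v_2]\cdots[v_{2k-1},v_{2k}]$.

Let us rewrite \eqref{eq:Cyc} as
\begin{equation}\label{eq:Conc}
 \varphi(p,ab)=\varphi(bp,a)+\varphi(pa,b).
\end{equation}
This allows us to make all arguments but the first lie in $V$, which proves the
spanning statement. By \eqref{eq:Const},
\[
 \varphi([v,w]p,v)=-\varphi([v,w]v,p)=-\tfrac12\varphi([v^2,w],p)=0 .
\]
So the defining expression for $\varphi^k$ is skew-symmetric in all $v_i$ and
$w_j$ together, and $\varphi^k$ is well defined.

Exact forms are spanned by $v^m\,dv\,\eta$ with $v\in V$ and constant $\eta$.
If $p$ commutes with $v$, then \eqref{eq:Conc} implies
$\varphi(p,v^{m+1})=(m+1)\varphi(pv^m,v)$. For $k\ge1$ take $p=\omega$. This
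element is a commutator, so $\varphi(v^m\omega,v)=0$. For $k=0$ take $p=v$.
Then $\varphi(v,v^m)=m\varphi(v^m,v)$, and $\varphi(v^m,v)=0$ by
skew-symmetry.
\end{proof}

The bimodule in the next proof is a generic form of the non-associative
bimodules over the superalgebra $\Bbbk+\Bbbk\sqrt1$ (see \cite{ST}).

\begin{prop}\label{prop:Short}
The algebra $U(\Alt)$ has an ideal $\mathcal K\subseteq U_3$, homogeneous in
each variable, such that $U(\Alt)/\mathcal K$ is a PI-algebra.
\end{prop}

\begin{proof}
Let $\alpha$ be a central variable, and let $\theta$ commute with $\Omega$ and
satisfy $\theta^2=\alpha$. The rule $v\mapsto v+dv\,\theta$ defines a
homomorphism $a\mapsto a_0+a_1\theta$ on $\Alt$, where $a_0$ is an even and
$a_1$ is an odd form with coefficients in $\Bbbk[\alpha]$. It sends $f\in S(V)$
to $f+df\,\theta$ and $[v,w]$ to $2\alpha\,dv\,dw$. It kills double
commutators.

Consider the Clifford algebra $\mathrm{Cl}$ over $\Bbbk[\alpha,\beta]$ with
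generators $\lambda,\rho$ and relations
\[
 \lambda^2=\alpha-\beta,\qquad \rho^2=-\alpha-\beta,\qquad
 \lambda\rho+\rho\lambda=\beta .
\]
Put $L_a=a_0+a_1\lambda$ and $R_a=a_0+a_1\rho$ in the ordinary tensor product
$\Omega\otimes\mathrm{Cl}$. The three expressions in \eqref{eq:Env} are all
equal to $\beta a_1b_1$. So we obtain a homomorphism from $U(\Alt)$ to the
PI-algebra $\Omega\otimes\mathrm{Cl}$. Let $\mathcal K$ be its kernel.

Filter $\mathrm{Cl}$ by $\deg\lambda=\deg\rho=1$, $\deg\beta=2$,
$\deg\alpha=0$. For $n\ge4$, apply Lemma~\ref{lem:Forms} to the maps
\eqref{eq:Two}. The induced map on $\gr_n$ acts as follows:
\[
 \varphi^k(\eta)\mapsto(2\alpha)^k\,d\eta\,\rho^n,\qquad
 \psi^k(\eta)\mapsto(2\alpha)^k\,d\eta\,\lambda\rho^{n-1}.
\]
The elements $\alpha^k\rho^n$ and $\alpha^k\lambda\rho^{n-1}$, $k\ge0$, are
linearly independent in $\gr_n\mathrm{Cl}$. Closed forms of positive degree are
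exact. Hence this map is injective for all $n\ge4$, and
$\mathcal K\subseteq U_3$.
\end{proof}

\subsection{Identities of multiplication algebras}

\begin{thm}\label{thm:PI}
Let $J$ be a T-ideal of $\Alt$ not contained in $\Jas$, and $B=\Alt/J$. Then
the algebra $M(B)\subseteq\End B^\#$ generated by all multiplications is a
PI-algebra. The Young diagrams of $B$ lie in a hook.
\end{thm}

\begin{proof}
Let $\fr$ be the image of $\Rad$ in $B$. By Theorem~\ref{thm:ZS}, the chain of
ideals $B_0=B^\#$, $B_{j+1}=\fr B_j+B_j\fr$ reaches zero. So the
multiplications by $\fr$ generate a nilpotent ideal of $M(B)$. It suffices to
show that $U(\bar B)$ is a PI-algebra, where $\bar B=B/\fr$.

The algebra $\bar B$ is an extension of the associative PI-algebra
$\Alt/(J+\Jas)$ by a quotient of $\Jas/\Rad\subseteq\Alt/\Joc$. So its
codimensions are exponentially bounded. Then the same is true for the
multilinear parts of $U_3\subseteq U(\bar B)$. By
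Proposition~\ref{prop:Short} and (A1), there is a constant $c>1$ such that the
multilinear part of $U(\bar B)$ in $m$ variables has dimension at most $c^m$.

There are 15 words of length at most 3 in the letters $L$ and $R$. Choose such
words $w_1,\dots,w_n$, with distinct free generators as their arguments. The
equation $\sum_\sigma c_\sigma w_{\sigma1}\cdots w_{\sigma n}=0$ imposes at
most $c^{3n}$ linear conditions on the coefficients $c_\sigma$. For large $n$
we have $15^nc^{3n}<n!$, so there is a nonzero solution common to all choices.
It gives a multilinear identity on $U_3$, and hence on the image of
$\mathcal K$. The quotient of $U(\bar B)$ by this image is a PI-algebra, so
$U(\bar B)$ is a PI-algebra.

Finally, $a\mapsto L_a$ embeds $B$ into $M(B)$. As a $\mathrm{GL}(V)$-module,
$M(B)$ is a quotient of a relatively free associative PI-algebra on
$V\oplus V$. The last statement follows from (A1) and the
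Littlewood---Richardson rule.
\end{proof}

\section{The Tits construction}\label{sec4}

\subsection{Coordinate spaces}

Let $\fs=\mathfrak{sl}_3(\Bbbk)$. By an $\fs$-superalgebra we mean a Lie
superalgebra $\fg$ on which $\fs$ acts locally finitely by even derivations.
Its \emph{coordinate space} is $\fa=\Hom_\fs(\fs,\fg)$. We regard $\fa$ as a
subspace of $\fg$ by means of $a\mapsto a(e_{13})$.

Let $\cL$ be the free Lie superalgebra on the spaces $\fs\otimes x_i^0$ (even)
and $\fs\otimes x_i^1$ (odd), $i\ge1$. Denote its coordinate space by $\Phi$,
and put $x_i=x_i^0+x_i^1\in\Phi$. Given $a_i\in\fa$, there is a unique morphism
$\cL\to\fg$ that sends $x_i^0,x_i^1$ to the even and odd parts of $a_i$. So
every $u\in\Phi$ is an operation $u(a_1,a_2,\dots)$ on $\fa$. A
\emph{subalgebra} of $\fa$ is a subspace closed under all these operations.
They include $\pi$ and the product $ab$, where $(ab)(e_{13})$ is the adjoint
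isotypic component of $[a(e_{12}),b(e_{23})]$.

For an alternative algebra $B$, the space
$\mathrm T(B)=\fs\otimes B\oplus D_{B,B}$ is a Lie algebra \cite{Tits, BGKN}.
Here $D_{B,B}$ is a subalgebra of $\End B$, $[\delta,s\otimes a]=s\otimes\delta(a)$, and
\begin{multline*}
 [s\otimes a,t\otimes b]=\tfrac12[s,t]\otimes(ab+ba)\\
 +\tfrac12\bigl(st+ts-\tfrac23\tr(st)\bigr)\otimes[a,b]
 +\tfrac13\tr(st)D_{a,b}.
\end{multline*}
With the sign rule, the same construction applies to alternative
superalgebras. The coordinate space of $\mathrm T(B)$ is $B$ with its original
product. So $\Phi$ maps onto the free alternative superalgebra on the
$x_i^0,x_i^1$. Denote by $\cR\subseteq\Phi$ the kernel of the map onto the
corresponding relatively free superalgebra of $\Alt/\Rad$. Its elements have
no terms of degree one. If $\cR$ vanishes on $\fa$, then $\fa$ is an
alternative superalgebra and all its operations are expressed through the
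product and $\pi$.

Let $\cL_d,\Phi_d,\cR_d$ be the parts of $\cL,\Phi,\cR$ in the first $d$
variables. The operations $u(x_1,\dots,x_d,y)$ linear in $y$ form an
associative algebra $A$ under composition. It is graded by the degree in $x$,
and $A^+$ denotes its part of positive degree. Let $A^\cR=A\cap\cR$, and let
$A_\nu$ be the ideal generated by $L_u,R_u$ with $u\in\Phi_d$,
$\deg u\ge\nu$.

\begin{lem}\label{lem:Nil}
For every $\nu$, the algebra $A^+$ is nilpotent modulo $A_\nu+A^\cR$.
\end{lem}

\begin{proof}
The algebra $A/A^\cR$ is generated by $\pi$ and the multiplications by
$x_i^0,x_i^1$. It has two ideals with zero intersection, which come from
$\Jas$ and $\Joc$. So it is enough to prove the claim modulo each of them.

In the associative case, a word of length $2\nu$ contains $\nu$ left or $\nu$
right multiplications, and thus lies in $A_\nu$. In the octonion case, a
nonzero word contains every odd generator at most 8 times. So a long nonzero
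word has a long subword in even generators. This subword lies in $A_\nu$,
since the graded algebra $U(B)$ is finite-dimensional when $B$ is the free
nilpotent alternative algebra of index $\nu$ on $d$ generators.
\end{proof}

\subsection{A finite-dimensional cover}

\begin{defn}
A finite-dimensional $\fs$-superalgebra $\fg$ over a field $K\supseteq\Bbbk$ is
called \emph{admissible} if it is generated by the images of the maps
$a\in\fa$ and has a nilpotent $\fs$-stable ideal $\mathfrak n$ with the
following properties: $\fg/\mathfrak n$ is a sum of trivial and adjoint
$\fs$-modules, and $\cR$ vanishes on its coordinate space.
\end{defn}

This class is closed under extension of scalars. Every subalgebra of $\fa$ is
the coordinate space of an admissible subalgebra of $\fg$.

\begin{thm}\label{thm:Cover}
Let $B$ be as in Theorem~\ref{thm:PI}, and $S=B^{(e)}$. There is an admissible
superalgebra $\fg$ such that every $u\in\Phi$ vanishing on its coordinate space
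$\fa$ vanishes on $S$.
\end{thm}

\begin{proof}
Let $M\subseteq\End S^\#$ be generated by the multiplications and $\pi$. By
Theorem~\ref{thm:PI}, applied to the Grassmann envelope of $S$, the even part
of $M$ is a PI-algebra (note that $\pi$ is central in it). Hence $M$ is a
PI-algebra \cite{BC}.

Put $\mathrm T=\mathrm T(S^\#)$, and let $z_1,\dots,z_{2e}$ be the generators
of $S$. The algebra $E_0\subseteq\End\mathrm T$ generated by $\ad\mathrm T$ and
$\pi$ is generated by $\pi$, $\ad(\fs\otimes1)$, and $\ad(\fs\otimes z_l)$. By
\eqref{eq:Dcyc}, we have $D_{S,S}=\sum_lD_{z_l,S}$. So $\mathrm T$ is a
quotient of the space $(S^\#)^{8+2e}$, and the generators of $E_0$ lift to
matrices over $M$. Thus $E_0$ is a finitely generated PI-algebra.

Let $\fr\subseteq S$ be the ideal that corresponds to $\Rad$. Put $S_0=S^\#$,
$S_{j+1}=\fr S_j+S_j\fr$, and
\[
 \mathrm T_j=\fs\otimes S_j+\{\delta\in D_{S,S}\mid\delta(S)\subseteq S_j\},
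 \qquad
 \mathrm T_j'=\mathrm T_{j+1}+\fs\otimes S_j+D_{S_j,S}.
\]
These are ideals of $\mathrm T$, and they vanish for large $j$. The formula for
$D_{a,b}$ shows that $[\fs\otimes\fr,\mathrm T_j]\subseteq\mathrm T'_j$ and
$[\fs\otimes\fr,\mathrm T'_j]\subseteq\mathrm T_{j+1}$. So
$\ad(\fs\otimes\fr)$ generates a nilpotent ideal of $E_0$. By (A2), there is a
homomorphism from $E_0$ to a matrix algebra $G$ over a field $K$ that has
nilpotent kernel and kills this ideal.

Let $P$ be the free associative algebra on $W=\bigoplus_l\fs\otimes z_l$. It is
the universal envelope of $\cL_e$. The map $\rho:P\to E_0\to G$ commutes with
the actions of $\fs$ and $\pi$, which are inner on $G$. Its kernel $J$ acts
nilpotently on $\mathrm T$.

Let $K'$ be the field of fractions of the domain $K\otimes_\Bbbk K$. Denote by
$G_1,G_2$ the scalar extensions of $G$ along the two embeddings $K\to K'$.
Consider the split null extension
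\[
 G'=(G_1\times G_2)\oplus T\bigl(G_1\otimes_{K'}(K'\otimes W)\otimes_{K'}G_2\bigr),
\]
where $G_1$ acts on the left and $G_2$ on the right. The rule
\[
 w\mapsto(\rho(w),\rho(w))+T(1\otimes w\otimes1),\qquad w\in W,
\]
defines a homomorphism $P\to G'$ that commutes with $\fs$ and $\pi$. The space
$G\otimes_\Bbbk W\otimes_\Bbbk G$ embeds into the second summand of $G'$. So
the kernel is $J^2$ by (A4). Repeating this step, we obtain an equivariant map
from $P$ to a finite-dimensional algebra $G''$ over a field $K''$ whose kernel
annihilates $\mathrm T$.

Let $\fg\subseteq G''$ be the $K''$-span of the image of $\cL_e$. Modulo a
nilpotent ideal, $G''$ is a product of scalar extensions of $G$. The image of
$\cL_e$ in this product is a quotient of a subalgebra of $\mathrm T$, and
$\fs\otimes\fr$ maps to zero. So $\fg$ is admissible. An element of $\cL_e$
that vanishes in $\fg$ acts trivially on $\mathrm T$, and
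$\ad(\fs\otimes a)\ne0$ for $0\ne a\in S$. Therefore, $S$ is a homomorphic
image of a $\Bbbk$-subalgebra of $\fa$.
\end{proof}

\section{Dotted variables}\label{sec5}

\subsection{Generic elements}

Fix an admissible superalgebra $\fg$ with $\fa\ne0$ and an integer
$d>(\dim\fg)^2$. Let $\cO=K[\fa^d]$, and regard $x_1,\dots,x_d$ as generic
elements of $\fa$. Denote by $F$ the image of $\Phi_d$ in $\cO\otimes_K\fa$.
From now on, subspaces, spans, and subalgebras of operators are taken over
$\Bbbk$, and gradings refer to the degree in $x$.

Consider polynomial maps $g(x;y_1,\dots,y_m)$ on $\fa^{d+m}$, with values in
$\fa$ or $K$, that are linear in each $y_j$. We call $y_j$ the \emph{dotted
variables}. The algebra $A$ acts on such maps in each dotted variable by
$y_j\mapsto a(y_j)$. Evaluating $g$ in the current algebra with $T^2=0$, we get
\[
 g(\dots,x_i+Ty,\dots)=g+T\,\partial_ig,
\]
where $\partial_ig$ has one more dotted variable $y$. For a multilinear
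polynomial $g$, this is the dialgebra polynomial $g(\dots,\dot x_i,\dots)$ of
\cite{GK}. We write $h(u)$ for the result of substituting $u\in\Phi_d$ for the
last dotted variable of $h$.

The operators $\partial_{i,u}:g\mapsto(\partial_ig)(u)$, $u\in\Phi_d$, span a
Lie algebra $\cW\supseteq\mathfrak{gl}_d(\Bbbk)$. Those with $\deg u\ge2$ span
its subalgebra $\cW^+$.

Let $E\subseteq\cO\otimes_K\End\fg$ be generated by $1$, $\pi$, the action of
$\fs$, and all $\ad x_i^0(s)$, $\ad x_i^1(s)$, $s\in\fs$. Every element of $A$
acts as the restriction to $\cO\otimes_K\fa$ of an element of $E$. Let $C$ be
the trace ring of $E$. It is graded and $\cW$-stable, and its component of
degree zero is $\Bbbk$. By (A3), $C$ is finitely generated and $CF$ is a finite
$C$-module. The elements of $E$ that contain a factor from
$\ad(\cO\otimes\mathfrak n)$ lie in a nilpotent ideal. Hence
\begin{equation}\label{eq:Gauge}
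 \partial_{i,r}(C)=0,\qquad r\in\cR_d .
\end{equation}

\subsection{Sections}

For a $\cW$-stable space $N$ of maps, put $\dot N=\sum_{i\le d}\partial_iN$.
Denote by $N^\infty$ the $\mathrm{GL}_\infty$-module generated by $N$ in the
space of maps in $x_1,x_2,\dots$.

\begin{lem}\label{lem:Shift}
The space $\dot N$ consists of the elements of $N^\infty$ that depend on
$x_1,\dots,x_{d+1}$ and are linear in $x_{d+1}=y$.

Suppose one of the following families of operators maps $N$ into a
$\cW$-stable space $N'$: the algebra $\cW$; the operators $\partial_{i,r}$ with
$r\in\cR_d$; the algebra $A^+$ in a given dotted variable; multiplications by a
$\cW$-stable subspace of $C$. Then the corresponding family in infinitely many
variables maps $N^\infty$ into $(N')^\infty$.
\end{lem}

\begin{proof}
By the Cauchy formula, all $\mathrm{GL}_\infty$-modules under consideration
have diagrams with at most $\dim\fa<d$ rows. So an inclusion between them may
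be checked after truncation, i.e., after setting $x_i=0$ for $i>d$. The
truncation of $N^\infty$ is $N$.

Let $H=\sum_{i\ge1}\partial_iN^\infty$. A map $h$ not involving $x_j$ lies in
$H$ if and only if $h(x_j)\in N^\infty$. A highest weight vector $h$ of $H$
does not involve $x_d,x_{d+1},\dots$, so $h=\partial_d(h(x_d))\in\dot N$. Hence
the truncation of $H$ is $\dot N$, which is the first statement.

In each of the four cases, the results of applying the family to $N^\infty$
span a $\mathrm{GL}_\infty$-module. Its truncation is spanned by the results of
applying the original family to $N$. In the first two cases, this uses the
description of the truncation of $H$.
\end{proof}

In particular, $\dot N$ is stable under $\cW$ and under $A$ in the new
variable. By induction,
\begin{equation}\label{eq:Subst}
 (\partial_{i_1}\cdots\partial_{i_n}g)(u_1,\dots,u_n)\in N,
 \qquad g\in N,\ u_j\in\Phi_d ,
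\end{equation}
and so $N$ is stable under all substitutions $x_i\mapsto u_i$. These statements
are valid for any coordinate space of dimension less than $d$.

Denote by $\cM$ the set of elements of $CF$ that vanish on $\fa_1^d$ for every
proper subalgebra $\fa_1$ of every scalar extension of $\fa$. It is a
$\cW$-stable $C$-module. Let $\cM^{(m)}$ be obtained from $\cM$ by $m$-fold
dotting. It lies in a multihomogeneous component of the module $CF$ formed with
$d+m$ variables, so it is a finite $C$-module. Its elements vanish whenever all
their arguments lie in a proper subalgebra.

\begin{defn}
A \emph{section} is a quotient $Y=N/N'$, where
$N'\subseteq N\subseteq\cM^{(m)}$ are stable under $C$, under $\cW$, and under
$A^+$ in each dotted variable. Its dimension is its Krull dimension as a
$C$-module. A graded subspace of $Y$ is \emph{invariant} if it is stable under
$\cW^+$ and under $A^+$ in each dotted variable. A section is
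\emph{Noetherian} if its invariant subspaces satisfy the ascending chain
condition.
\end{defn}

Note that an invariant subspace need not be a $C$-module. By
Lemma~\ref{lem:Shift}, $\dot Y=\dot N/\dot N'$ is a section. If $Y$ is
annihilated by a $\cW$-stable ideal of $C$, then so is $\dot Y$.

\begin{lem}\label{lem:Dot}
If $\dot Y$ is Noetherian, then so is $Y$.
\end{lem}

\begin{proof}
For an invariant subspace $I\subseteq Y$, let $I'$ be the set of all
$(h_1,\dots,h_d)\in\dot Y^d$ such that
\[
 \sum_ih_i(x_i)\in I,\qquad h_i(u)\in I\quad\text{for all $i$ and all
 $u\in\Phi_d$ with }\deg u\ge2 .
\]
For $\delta\in\cW^+$ we have $(\delta h)(u)=\delta(h(u))-h(\delta u)$. An
element $a\in A^+$ in the new variable replaces $h(u)$ with $h(a(u))$. The
actions in the old dotted variables commute with the substitution of $u$. So
$I'$ is invariant. By the Euler formula, a homogeneous element $g$ of positive
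degree lies in $I$ if and only if $(\partial_1g,\dots,\partial_dg)\in I'$. It
remains to note that the component of degree zero in $Y$ is
finite-dimensional.
\end{proof}

Let us call a nonzero section \emph{prime} if it is a torsion-free module over
$C/\fp$ for a $\cW$-stable prime ideal $\fp$, and all its nonzero subsections
have the same rank.

\begin{lem}\label{lem:Filtr}
Every section has a finite filtration whose factors are prime sections.
\end{lem}

\begin{proof}
Let $\fp$ be maximal among the associated primes of $Y\ne0$. The set of
elements killed by a power of $\fp$ is $\cW$-stable. Hence so are its
annihilator and the radical $\fp$ of this annihilator. The elements killed by
$\fp$ form a subsection that is torsion-free over $C/\fp$. Its nonzero
subsection of minimal rank is prime. Now use that $Y$ is a finite $C$-module.
\end{proof}

\subsection{Quotients of the trace ring}\label{subsec5.3}

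Fix a $\cW$-stable prime ideal $\fp\ne C^+$, and put $\bar C=C/\fp$. Let $Q$ be
the field of fractions of $\bar C$, let $\mathbb F$ be its algebraic closure,
and let $\xi:C\to\mathbb F$ be the natural map. The representation $M_\xi$ of
(A3) is a module over $\fs\ltimes\cL_d$. Denote by $\fb$ the coordinate space
of the $\mathbb F$-span of the image of $\cL_d$ in $\End M_\xi$. Then
$\dim\fb<d$. Since $M_\xi$ is semisimple, it is killed by the nilpotent ideals
of $E$. So $\cR$ vanishes on $\fb$, and $\fb$ is an alternative superalgebra.

\begin{lem}\label{lem:Model}
Computing traces on $M_\xi$ gives embeddings
\[
 \bar C\subseteq\mathbb F[\fb^d],\qquad
 \dot C/\dot\fp\subseteq\mathbb F[\fb^d]\otimes_{\mathbb F}\fb^* .
\]
They commute with $\cW$, and the second one commutes with $A$. Suppose
$C'\supseteq\bar C$ is a domain, finite over $\bar C$, and the actions of $\cW$
and $\mathrm{GL}_d$ extend to $C'$, the latter rationally. Then the first
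embedding extends to a $\cW$-equivariant embedding of $C'$.
\end{lem}

\begin{proof}
Write $c\in C^\infty$ as a polynomial in traces, and evaluate it on $M_\xi$ at
a tuple $(b_i)$ of elements of $\fb$. If each $b_i$ is the image of some
$u_i\in\Phi_d$, then the result is $\xi(c(u_1,u_2,\dots))$. Such tuples are
Zariski dense. So we get a well-defined homomorphism. By \eqref{eq:Subst}, the
truncation of its kernel is $\fp$, and hence the kernel is $\fp^\infty$. This
gives both embeddings.

The tuples that span $\fb$ form one orbit of $\mathrm{GL}_d(\mathbb F)$ in
$\fb^d$. Its stabilizers are connected, and its complement has codimension at
least two. Evaluation at a point of this orbit has a nonempty finite set of
extensions to $C'$. Each of them is fixed by the stabilizer. So one of them
defines a homomorphism from $C'$ to the regular functions on the orbit, i.e.,
to $\mathbb F[\fb^d]$. This map is injective, since every nonzero ideal of $C'$
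meets $\bar C$. It commutes with $\cW$, since derivations extend uniquely to
algebraic extensions.
\end{proof}

For an alternative superalgebra $\fb$ over $\mathbb F$ with $\dim\fb<d$, let
$F_\fb$ be the image of $\Phi_d$ in $\mathbb F[\fb^d]\otimes\fb$. Let $Z_\fb$
be the $\Bbbk$-algebra generated by the traces of elements of $A$ on $\fb$. By
\eqref{eq:Env}, the image of $A$ is finitely generated. So $Z_\fb$ is finitely
generated and $Z_\fb F_\fb$ is a finite $Z_\fb$-module, by (A3).

\section{The finite basis property}\label{sec6}

\subsection{Central operators}

The following lemma is a variant of a standard graded argument
\cite[Section~8]{ATV}.

\begin{lem}\label{lem:Hilbert}
Let $Z=\Bbbk\oplus Z^+$ be a finitely generated commutative graded algebra, $Y$
a non-negatively graded $Z$-module, and $\Theta$ a set of homogeneous operators
on $Y$. Suppose that for $\theta\in\Theta$ and homogeneous $z\in Z$, the
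commutator $[\theta,z]$ is the multiplication by an element of $Z_{>\deg z}$.
If the graded $\Theta$-stable subspaces of $Y/Z^+Y$ satisfy the ascending chain
condition, then so do the graded $\Theta$-stable $Z$-submodules of $Y$.
\end{lem}

\begin{proof}
Filter $Y$ by the subspaces $Z_{\ge j}Y$. On $\gr Y$, the operators from
$\Theta$ commute with $Z$, and $\gr Y$ is a quotient of $Z\otimes(Y/Z^+Y)$. The
chain condition holds in this tensor product by the Hilbert basis theorem for
modules. The filtration is finite in each degree, so passing to $\gr$ preserves
strict inclusions of graded submodules.
\end{proof}

For a section $Y$, denote by $\cB(Y)\subseteq\End Y$ the non-unital algebra
generated by the operators $\partial_{i,r}$, $r\in\cR_d$, and by the actions of
$A^+$ in the dotted variables. By \eqref{eq:Gauge}, it consists of $C$-linear
operators. It is normalized by $\cW$ and preserves all invariant subspaces.

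\begin{prop}\label{prop:Control}
Let $Y$ be a prime section of positive dimension with $\cB(Y)\ne0$. If all
sections of smaller dimension are Noetherian, then $Y$ is Noetherian.
\end{prop}

\begin{proof}
We use the notation of Subsection~\ref{subsec5.3} for the annihilator $\fp$ of
$Y$. Put $\cB=\cB(Y)$ and $Y_Q=Q\otimes_{\bar C}Y$. The Lie algebra $\cW$ acts
by derivations on the finite-dimensional $Q$-algebra
$\Lambda=Q\cB\subseteq\End_QY_Q$. Derivations preserve the radical and kill
central idempotents. Since $Y$ is prime, $\Lambda$ is simple and contains the
identity operator. Let $Q'$ be its center, and $\fc=\cB\cap Q'$. Evaluating a
multilinear central polynomial of $\Lambda$ on $\cB$, we see that $\fc\ne0$.
The algebra $\fc$ is $\cW$-stable and has no elements of degree zero.

Apply Lemma~\ref{lem:Model} to $C'=\bar C[\fc]\subseteq\End_CY$. It allows us
to assume $\fc\subseteq\mathbb F[\fb^d]$. Let $f$ be a nonzero complete
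linearization of a homogeneous element of $\fc$. It is a multilinear form on
$\fb$, say of degree $p$, and $f(F_\fb,\dots,F_\fb)\subseteq\fc$ by
\eqref{eq:Subst}. Replace $\fb$ with its quotient by the largest ideal on which
$f$ vanishes in each argument. Then the functionals
\[
 \ell(y)=f(u_1,\dots,a(y),\dots,u_p),\qquad u_j\in F_\fb,\ a\in A,
\]
span the dual space of $\fb$ over the field $\mathbb F(\fb^d)$. Let
$n=\dim\fb$, and let $W$ be the span of the determinants
\[
 \det\bigl(\ell_i(v_j)\bigr)_{i,j=1}^n,\qquad v_j\in F_\fb ,
\]
where $\ell_i$ are such functionals. Then $W$ is a nonzero $\cW$-stable
subspace of $\fc$. For $a\in A$, the product of such a determinant by the trace
of $a$ is the sum of the $n$ determinants in which one $v_j$ is replaced with
$a(v_j)$. So $W$ is a $Z_\fb$-module. It is a finite one, because it lies in
the $Z_\fb$-span of products of $n$ values of $f$, and $Z_\fb F_\fb$ is finite.

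Thus $Z=Z_\fb[W]$ is a finitely generated $\cW$-stable graded algebra. It lies
in the field of fractions of $C'$, and hence in $Q'$. Its ideal
$\fz=WZ=\sum_{j\ge1}W^j$ is nonzero and is contained in $\cB$.

Put $Y^*=\fz Y$. This is a subsection of $Y$ and a $Z$-module. The sections
$Y/Y^*$, $Y^*/Z^+Y^*$, and $Y^*/\fz^jY^*$ are torsion $\bar C$-modules, so they
are Noetherian. Let $\Theta$ consist of the homogeneous elements of $\cW^+$ and
of $A^+$ in the dotted variables. Lemma~\ref{lem:Hilbert} applies to the
$Z$-module $Y^*$. It also applies to the module $\bigoplus_{j\ge0}\fz^jY^*$
over the Rees algebra $\bigoplus_{j\ge0}\fz^j$, graded by the degree in $x$.
In both cases the quotient to be checked is $Y^*/Z^+Y^*$.

Consider an ascending chain $(I_k)$ of invariant subspaces of $Y^*$ with union
$I$. By the first application, $ZI=ZI_{k_0}$ for some $k_0$. By the second, the
submodule $\bigoplus_j(ZI\cap\fz^jY^*)$ is generated by finitely many of its
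summands. So for large $j$ we have
\[
 I\cap\fz^jY^*\subseteq\fz ZI=\fz I_{k_0}\subseteq I_{k_0}.
\]
The chain stabilizes modulo $\fz^jY^*$, and therefore it stabilizes. Hence
$Y^*$ and $Y$ are Noetherian.
\end{proof}

\subsection{Toral points}

It remains to treat the sections with $\cB(Y)=0$. The difficulty is that a
nilpotent alternative superalgebra can act non-nilpotently on a bimodule.

\begin{defn}
A homomorphism $\xi:C\to\Bbbk$ is a \emph{toral point} if $\xi(C^+)\ne0$ and
there is $\nu$ such that $M_\xi$ is annihilated by $u(\fs)$ for all
$u\in\Phi_d$ of degree at least $\nu$.
\end{defn}

\begin{lem}\label{lem:Toral}
If $\cB(Y)=0$, then the support of $Y$ contains no toral points.
\end{lem}

\begin{proof}
Let $\xi$ be a toral point with kernel $\fm$, and let $\mathfrak h$ be the
image of $\cL_d$ in $\End M_\xi$. Since $\fg$ is admissible, $\mathfrak h$ is a
sum of trivial and adjoint $\fs$-modules. So $\fs$ acts trivially on the image
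of the component of $\cL_d$ of any degree $j\ge\nu$. The image of the component
of degree $j+1$ is then both trivial and a sum of adjoint modules, so it is
zero. Thus $\mathfrak h$ is nilpotent.

If all even elements of $\mathfrak h$ were nilpotent operators, the Engel
theorem for superalgebras would give $\xi(C^+)=0$. The nilpotent operators in
the even part $\mathfrak h_{\bar0}$ form a subspace by the Lie theorem. This
subspace contains $[\fs,\mathfrak h_{\bar0}]$, which lies in the nilpotent
radical of $\fs\ltimes\mathfrak h_{\bar0}$. Hence there is an even
$\fs$-invariant element $\tau\in\cL_d$ that is not nilpotent on $M_\xi$. Put
$t=\ad\tau$. It is a derivation of $\cO\otimes\fg$ that commutes with $\fs$ and
$\pi$, and it defines an element of $A^+$. Some non-leading coefficient
$c\in C$ of its characteristic polynomial on $\fg$ satisfies $\xi(c)\ne0$.

Let $Y=N/N'$ have $m$ dotted variables, and let $g\in N$ be homogeneous of
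degree $n$. Denote by $Y^{(n)}$ the result of dotting $Y$ $n$ times. Put
$k=m+n$, and let $t_j$ be the action of $t$ in the $j$th dotted variable.

We claim that $t_1,\dots,t_k$ are nilpotent on $Y^{(n)}/\fm Y^{(n)}$. By
Lemma~\ref{lem:Shift} and the condition $\cB(Y)=0$, the section $Y^{(n)}$ is
killed by $A^+$ in the old variables and by $A^\cR$ in the new ones. By
Lemma~\ref{lem:Nil}, a power of $t$ is congruent modulo $A^\cR$ to an element
of $A_\nu$. This element is the restriction of some $w\in E$ that annihilates
$M_\xi$. The non-leading coefficients of the characteristic polynomial of $w$
lie in $\fm$, so the claim follows from the Cayley---Hamilton theorem.

Consider $h=\partial_{i_1}\cdots\partial_{i_n}g$. It does not depend on $x$. So
it is a $k$-linear map on $\fa$ that vanishes on all proper subalgebras. Over
the algebraic closure of the field of fractions of $\cO$, decompose $\fa$ into
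the root subspaces $\fa_\lambda$ of $t$. Suppose $h$ does not vanish on
$\fa_{\lambda_1}\times\dots\times\fa_{\lambda_k}$. Then these subspaces
generate $\fa$, and hence $\fg$. Since $t$ is a derivation, all its eigenvalues
on $\fg$ are integral linear combinations of $\lambda_1,\dots,\lambda_k$.
Therefore, $c=f_\lambda(\lambda_1,\dots,\lambda_k)$ for an integer polynomial
$f_\lambda$ without constant term. It follows that $h$ is killed by a power of
\[
 \prod_\lambda\bigl(c-f_\lambda(t_1,\dots,t_k)\bigr),
\]
where the product is taken over all such tuples $\lambda$.

This $C$-linear operator is invertible on $Y^{(n)}/\fm Y^{(n)}$. By the
Nakayama lemma, it is surjective, and hence bijective, on the localization
$Y^{(n)}_\fm$. So $h=0$ in this localization. Substitution for dotted variables
is $C$-linear, and
\[
 n!\,g=\sum_{i_1,\dots,i_n}
 (\partial_{i_1}\cdots\partial_{i_n}g)(x_{i_1},\dots,x_{i_n}).
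\]
Thus $g=0$ in $Y_\fm$, and $Y_\fm=0$.
\end{proof}

\begin{lem}\label{lem:Unit}
Suppose a $\cW$-stable prime ideal $\fp\ne C^+$ is not contained in the kernel
of a toral point. Then some $a\in A^+$ acts bijectively on
$Q\otimes_{\bar C}(\dot C/\dot\fp)$.
\end{lem}

\begin{proof}
We use the notation of Subsection~\ref{subsec5.3}. Consider the finitely
generated graded algebra $\bar C Z_\fb\subseteq\mathbb F[\fb^d]$ and its
homomorphism $\eta$ to $\Bbbk$ that kills $Z_\fb^+$. Since $Z_\fb F_\fb$ is a
finite module, all elements of $F_\fb$ of large degree lie in $Z_\fb^+F_\fb$.
So for $u\in\Phi_d$ of large degree, $w\in E$, and $s\in\fs$, the image of
$\tr(w\ad u(s))$ lies in $Z_\fb^+\bar C$ and is killed by $\eta$. This means
that $u(\fs)$ annihilates the semisimple representation attached to the
restriction of $\eta$ to $C$. There are no toral points, so $\eta$ kills
$\bar C^+$. Hence $\bar CZ_\fb$ is finite over $Z_\fb$.

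Let $\fr$ be an ideal of $\fb$ with $\fr^2=0$, and let $r\in\fr$. The ideal
$\fr$ annihilates $\fb/\fr$ and $\fr$. So the derivative with respect to $x_d$
in the direction $r$ kills $Z_\fb$. Then it kills $\bar C$ as well, since
$\bar C$ is algebraic over $Z_\fb$. Apply it to $\tr(w\ad x_d(s))$, where
$w\in E$ does not involve $x_d$, and let $x_1,\dots,x_{d-1}$ take values that
span $\fb$. We find that $\tr(w\,r(s))=0$ on $M_\xi$ for all $w$ in the image
of $E$. As $M_\xi$ is semisimple, $r=0$.

By the remark after Theorem~\ref{thm:ZS}, the superalgebra $\fb$ is unital. The
space $F_\fb$ spans $\fb$ over the field $\mathbb F(\fb^d)$, so it contains an
element $u$ with $\det L_u\ne0$. By Lemma~\ref{lem:Model}, $a=L_u$ acts
injectively on the finite $\bar C$-module $\dot C/\dot\fp$. Hence it acts
bijectively on its tensor product with $Q$.
\end{proof}

\subsection{The chain condition}

\begin{prop}\label{prop:Sections}
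Every section is Noetherian.
\end{prop}

\begin{proof}
We proceed by induction on the dimension, for all numbers of dotted variables
at once. A section of dimension zero is finite-dimensional. By
Lemma~\ref{lem:Filtr}, it is enough to consider a prime section of positive
dimension. Let $\fp$ be its annihilator. If the algebra $\cB$ of this section
is nonzero, then Proposition~\ref{prop:Control} applies. Otherwise,
Lemmas~\ref{lem:Toral} and~\ref{lem:Unit} provide $a\in A^+$ that acts
bijectively on $Q\otimes_{\bar C}(\dot C/\dot\fp)$. Let us show that in this
case every section $Y$ annihilated by $\fp$ is Noetherian.

Suppose $Y$ is generated over $C$ by elements of degree at most $p$. We use
induction on $p$, starting with $p=-1$, where $Y=0$. By Lemma~\ref{lem:Shift},
the products of elements of $\dot C$ and $Y$ span a subsection
$X\subseteq\dot Y$, which is a quotient of
$(\dot C/\dot\fp)\otimes_{\bar C}Y$. Since
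\[
 \partial_i(cg)=(\partial_ic)g+c\,\partial_ig,
\]
the section $\dot Y/X$ is generated in degrees at most $p-1$. So it is
Noetherian.

The element $a$, acting in the new variable, is bijective on
$Q\otimes_{\bar C}X$. Therefore, every prime factor $X'$ of $X$ either has
dimension less than $\dim\bar C$ or satisfies $\cB(X')\ne0$. In both cases $X'$
is Noetherian, by the first induction or by Proposition~\ref{prop:Control}.
Thus $\dot Y$ is Noetherian, and so is $Y$ by Lemma~\ref{lem:Dot}.
\end{proof}

\begin{thm}\label{thm:Generic}
Let $\fg$ be admissible and $d>(\dim\fg)^2$. Then the graded $\cW^+$-stable
subspaces of $F$ satisfy the ascending chain condition.
\end{thm}

\begin{proof}
We use induction on $\dim\fa$, the case $\fa=0$ being trivial. The condition
holds in $F\cap\cM$ by Proposition~\ref{prop:Sections}. The proper subalgebras
of $\fa$ form closed subvarieties of Grassmannians. The generic points of their
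irreducible components give finitely many proper subalgebras $\fa_j$ of scalar
extensions of $\fa$. An element of $F$ lies in $\cM$ if and only if it vanishes
on all $\fa_j^d$. So $F/(F\cap\cM)$ embeds into the product of the spaces $F$
constructed for the $\fa_j$. The induction hypothesis applies to each of them.
\end{proof}

\begin{thm}\label{thm:Tspaces}
Let $J$ be a T-ideal of $\Alt$ not contained in $\Jas$. Then the T-spaces of
$B=\Alt/J$ satisfy the ascending chain condition.
\end{thm}

\begin{proof}
By Theorem~\ref{thm:PI} and Subsection~\ref{subsec2.1}, there is $e$ such that
a T-space $I\subseteq B$ is determined by $I^{(e)}\subseteq S=B^{(e)}$. Take
$\fg$ from Theorem~\ref{thm:Cover}, and choose $d\ge e$ with $d>(\dim\fg)^2$.
The elements of $F$ are well-defined operations on $S$. Put
\[
 \tilde I=\{u\in F\mid u(S,\dots,S)\subseteq I^{(e)}\}.
\]
This subspace is stable under substitutions, so it is graded and $\cW$-stable.

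Consider the surjection $F\to S$ that sends $x_i^0,x_i^1$ to the generators of
$S$ for $i\le e$ and to zero for $i>e$. It maps $\tilde I$ onto $I^{(e)}$,
because $I^{(e)}$ is stable under the even endomorphisms of $S$. So
$I\mapsto\tilde I$ preserves strict inclusions, and
Theorem~\ref{thm:Generic} applies.
\end{proof}

\begin{thm}\label{thm:Main}
Every variety of alternative algebras over a field of characteristic zero has a
finite basis of identities.
\end{thm}

\begin{proof}
Let $(I_k)$ be an ascending chain of T-ideals of $\Alt$. The chain
$(I_k+\Jas)$ stabilizes by Kemer's theorem \cite{Kem}. Take $J$ from
Lemma~\ref{lem:Split}. The ideal $\Jas$ embeds into $\Alt/J$, so the chain
$(I_k\cap\Jas)$ stabilizes by Theorem~\ref{thm:Tspaces}. Hence $(I_k)$
stabilizes, and every T-ideal of $\Alt$ is finitely generated.
\end{proof}

\begin{rem}
With Shchigolev's theorem \cite{Shch} in place of Kemer's theorem, the same
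argument shows that every T-space of $\Alt$ is finitely generated.
\end{rem}

\begin{rem}
Sections~\ref{sec5} and~\ref{sec6} deal with Lie superalgebras, but they depend
on the alternative coordinates, in particular through Lemmas~\ref{lem:Nil}
and~\ref{lem:Unit}. We make no claim about the Specht problem for Lie or Jordan
algebras.
\end{rem}

\end{document}
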